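# Ordered finite groups form a Ramsey class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that finite groups equipped with an arbitrary linear order, identity first, form a Ramsey class. This answers the question whether the class of finite groups has a precompact Ramsey expansion. We also compute the Ramsey degree of every finite group and the universal minimal flow of the automorphism group of Hall's universal group. The main tool is a conditional independence theorem for measure-preserving actions of Hall's group.

## 1. Introduction

For structures $A,B,C$, write $C\to(B)^A_{k,t}$ if for every $k$-colouring of the embeddings $A\to C$ there is an embedding $w:B\to C$ such that the embeddings $w\circ e$, for $e:A\to B$, receive at most $t$ colours. The *Ramsey degree* $t(A)$ in a class is the least $t$ such that, for all $B$ in the class and all $k$, some such $C$ lies in the class. A class is *Ramsey* if all its degrees are 1.

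Mašulović [12] records the following long-standing problem, which also appears in the survey of Hubička and Konečný [9].

> Does the class of all finite groups have a precompact Ramsey expansion? Equivalently, does every finite group have finite Ramsey degree?

**Previous results.** The classical results concern abelian groups. Graham, Leeb and Rothschild [7] treated elementary abelian groups, and Deuber–Rothschild [6] and Voigt [17] studied finite abelian groups. For all finite groups, Mašulović [12] proved the dual statement, in which epimorphisms are coloured.

Recent results have been negative. Mašulović and Toljić [13] showed that Hall's universal group does not have finite big Ramsey degrees. Brenner, Hubička, Jahel and Nešetřil [4] showed that strong amalgamation and the extension property for partial automorphisms, both of which finite groups have, do not imply a precompact Ramsey expansion. They also report a negative answer for Baudisch's class of 2-step nilpotent groups of odd prime exponent.

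**New results.** We answer the question positively. An *ordered group* will mean a group with a linear order on its underlying set in which the identity is least. No compatibility with multiplication is required.

**Theorem A.** *The class of ordered finite groups is Ramsey.*

To obtain exact degrees we use a smaller expansion. Let $p$ be a prime and $Z$ a cyclic $p$-subgroup, possibly trivial, of a locally finite group. Its *$p$-children* are the cyclic subgroups of order $p|Z|$ containing $Z$. A *root order* on the group consists of:

- a linear order $\prec$ on the $p$-children of $Z$, for each pair $(p,Z)$;
- a generator $x_Z$ of each such $Z$, with $x_Y^p=x_Z$ whenever $Y$ is a $p$-child of $Z$.

Let $H$ be Hall's universal group [8]. It is countable and locally finite, and it contains every countable locally finite group. Every isomorphism between its finite subgroups is induced by conjugation.

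**Theorem B.** *Root-ordered finite groups form a Ramsey class. In the class of all finite groups,*
$$t(A)=\prod_{p}\ \prod_{Z}\ d_p(Z)!\;q_p(Z)^{d_p(Z)}.$$
*Here $Z$ ranges over the cyclic $p$-subgroups of $A$, $d_p(Z)$ is the number of $p$-children of $Z$ in $A$, $q_p(1)=p-1$, and $q_p(Z)=p$ for $Z\ne1$.*

*The universal minimal flow of $\operatorname{Aut}(H)$ is the compact metrizable space of root orders on $H$. It has exactly one invariant probability measure.*

When subgroups are coloured instead of embeddings, the degree is $t(A)/|\operatorname{Aut}A|$. This equals 1 for cyclic groups and the Klein four-group, 2 for $S_3$ and $Q_8$, and 30 for $(\mathbb Z/2)^3$.

Both theorems follow from a result in ergodic theory. Let $H$ act on a standard probability space, preserving the measure. For finite $K\le H$, let $\Sigma(K)$ be the $\sigma$-algebra of sets invariant under the centralizer $C_H(K)$, modulo null sets. Call the action a *system* if these algebras generate the whole $\sigma$-algebra.

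**Theorem C.** *Every system has an extension in which, for all finite $K_0,\dots,K_m\le H$, the algebras $\Sigma(K_0)$ and $\bigvee_{i\ge1}\Sigma(K_i)$ are conditionally independent over $\bigvee_{i\ge1}\Sigma(K_0\cap K_i)$.*

A counterexample to Theorem A would give an invariant random colouring. Theorem C lets us sample that colouring on a family of overlapping finite groups, even if the family lies in no common group. Ramsey's theorem applied to such a family gives a contradiction. The argument gives no explicit bounds.

**Sources of the method.** Sated extensions are due to Austin [2]. Statements like the case $m=1$ of Theorem C were proved for other automorphism groups in [3, 10]. The general case is of Aldous–Hoover type; compare [1, 5]. We use Neumann's permutational products [14], taken over all transversals as in Shelah [16]. Lemma 5 combines the Cauchy–Schwarz method with an analogue of Zykov symmetrization. Section 3.4 is modelled on the prism proof that inner automorphisms act trivially on group homology.

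## 2. Preliminaries

Functions are real-valued, and $f\perp\mathcal A$ means $\mathbb E(f\mid\mathcal A)=0$. We write $[n]=\{1,\dots,n\}$, $I+b=I\cup\{b\}$ and $I-l=I\setminus\{l\}$.

### Transport

Let $e:K\to K'$ be an isomorphism between finite subgroups of $H$. Any element of $H$ inducing $e$ gives a measure-preserving isomorphism $\Sigma(K)\to\Sigma(K')$, independent of the element chosen. We call this *transport along $e$*. It respects composition and restriction to subgroups.

Hence $\Sigma(K)$ makes sense for an abstract finite group $K$, functorially in embeddings. Taking direct limits, it also makes sense for countable locally finite groups. We may therefore compute in any finite overgroup of the groups under consideration.

### Sated systems

A system $X$ is *sated* if for every system $\widetilde X$ extending it, all finite $E_1,\dots,E_m\le H$ and all $f\in L^2(X)$,
$$\mathbb E\Big(f\Bigm|\bigvee_i\widetilde\Sigma(E_i)\Big)=\mathbb E\Big(f\Bigm|\bigvee_i\Sigma(E_i)\Big).$$

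**Lemma 1.** *Every system has a sated extension.*

*Proof.* This is Austin's energy increment argument. Build extensions $X_0\leftarrow X_1\leftarrow\cdots$. At stage $n$, treat one function $f$ and one list $(E_i)$. Choose $X_{n+1}$ so that $\|\mathbb E(f\mid\bigvee\Sigma(E_i))\|_2$ is within $2^{-n}$ of its supremum over extensions of $X_n$.

Arrange that every list, paired with every $f$ in a countable dense subset of each $L^2(X_j)$, is treated infinitely often. No extension of the inverse limit increases any of these norms, so the inverse limit is sated. ∎

### Functors

Let $C$ be a finite group. A *functor over $C$* assigns to each finite group $D\ge C$ a finite group $\Gamma(D)\ge D$. To each embedding $e$ fixing $C$ pointwise it assigns an embedding $\Gamma(e)$ extending $e$, respecting identities and composition. For $C\le E\le D$, we regard $\Gamma(E)$ as a subgroup of $\Gamma(D)$.

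**Lemma 2.** *Let $X$ be sated, let $\Gamma$ be a functor over $C$, and let $C\le E_i\le K$ for $i\in[m]$. For $f\in L^2(\Sigma(K))$ we have, inside $\Sigma(\Gamma(K))$,*
$$\mathbb E\Big(f\Bigm|\bigvee_i\Sigma(\Gamma(E_i))\Big)=\mathbb E\Big(f\Bigm|\bigvee_i\Sigma(E_i)\Big).$$

*Proof.* Assume $K\le H$. Let $\Gamma(H)\ge H$ be the direct limit of the groups $\Gamma(D)$ for finite $C\le D\le H$. By functoriality, conjugation by $C_H(C)$ extends to an action on $\Gamma(H)$. By transport, $Y=\Sigma(\Gamma(H))$ becomes an extension of the $C_H(C)$-action on $X=\Sigma(H)$. The group $C_H(E_i)$ fixes $\Gamma(E_i)$ pointwise, so it fixes $\Sigma(\Gamma(E_i))$ pointwise.

We use [2, Theorem 2.1]: if a countable group acts on $X$ and $Y\to X$ is an extension of the action of a subgroup, then there is an extension $\widetilde X\to X$ of the whole action which factors through $Y$, equivariantly for the subgroup.

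In this extension, $\Sigma(\Gamma(E_i))\subseteq\widetilde\Sigma(E_i)$. The factor of $\widetilde X$ generated by all the $\widetilde\Sigma(D)$ is a system extending $X$, so satedness gives the equality. ∎

One functor over the trivial group is the wreath product $D\mapsto N^D\rtimes D$, where $N$ is fixed and $D$ acts by left translation. On embeddings, functions are extended by the identity of $N$.

Here is another. Suppose $C\le D$ and $C\le L$. For left transversals $S$ of $C$ in $D$ and $T$ of $C$ in $L$, let $D$ and $L$ act on $S\times T\times C$ by
$$(s,t,c)d=(s',t,c')\ \text{ if }scd=s'c',\qquad (s,t,c)l=(s,t',c')\ \text{ if }tcl=t'c'.$$
Both actions are free, and they agree on $C$. Let $D\circ_CL$ be the finite group they generate on the disjoint union of these sets over all pairs $(S,T)$.

**Lemma 3.**

1. *The assignment $D\mapsto D\circ_CL$ is a functor over $C$, and $C\circ_CL=L$.*
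2. *If $C\le E\le D$, then $D\cap(E\circ_CL)=E$.*
3. *Suppose $D_0\le D$, $L_0\le L$ and $D_0\cap C=L_0\cap C=C_0$. There is a homomorphism $\langle D_0,L_0\rangle\to D_0\circ_{C_0}L_0$ which is the identity on $D_0$ and $L_0$.*

*Proof.* Let $C\le E\le D$. For each coset $dE$, the set $(S\cap dE)\times T\times C$ is invariant under $E$ and $L$. Left multiplication by $d^{-1}$ identifies it with one of the sets defining $E\circ_CL$, and all those sets occur. Thus $\langle E,L\rangle\cong E\circ_CL$ canonically, which gives (1). An element of $D$ preserving these sets lies in $E$, which gives (2).

For (3), transversals $S_0,T_0$ of $C_0$ in $D_0,L_0$ extend to transversals $S,T$. The subset $S_0\times T_0\times C_0$ is invariant under $D_0$ and $L_0$. Restrict to these subsets. ∎

## 3. Proof of Theorem C

Fix a sated system. For a list $(K_0,\dots,K_m)$ of subgroups of a finite group, put
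$$\mathcal J=\bigvee_{i\ge1}\Sigma(K_i),\qquad \partial K_0=\bigvee_{i\ge1}\Sigma(K_0\cap K_i).$$
The list is *good at $K_0$* if $\Sigma(K_0)$ and $\mathcal J$ are conditionally independent over $\partial K_0$. Each of the following is equivalent to this:

- $\mathbb E(f\mid\mathcal J)=\mathbb E(f\mid\partial K_0)$ for all $f\in L^2(\Sigma(K_0))$;
- $\mathbb E(g\mid\Sigma(K_0))$ is $\partial K_0$-measurable for all $g\in L^2(\mathcal J)$;
- $\mathbb E(f_0\cdots f_m)=0$ whenever $f_i\in L^\infty(\Sigma(K_i))$ and $f_0\perp\partial K_0$.

We prove that all lists are good, by induction on $m$. With Lemma 1 this gives Theorem C. The case $m=0$ is trivial. **For the rest of this section, $m\ge1$ and all lists of at most $m$ groups are assumed good.**

**Lemma 4.**

1. *If $K_i\le K_0$ for some $i\ge1$, then $(K_0,\dots,K_m)$ is good at $K_0$.*
2. *A list of $m+1$ groups which is good at one member is good at every member.*

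*Proof.* (1) Say $K_1\le K_0$. By induction, $f_1\mathbb E(f_2\cdots f_m\mid\Sigma(K_0))$ is $\partial K_0$-measurable.

(2) Suppose the list is good at $K_1$, and let $f_0\perp\partial K_0$. In $\mathbb E(f_0\cdots f_m)$ we may replace $f_1$ by $\mathbb E(f_1\mid\partial K_1)$. This is an $L^2$-limit of sums of products $\prod_{j\ne1}u_j$ with $u_j\in L^\infty(\Sigma(K_1\cap K_j))$. Each resulting term $\mathbb E(f_0u_0\prod_{j\ge2}f_ju_j)$ vanishes by (1), applied to $(K_0,K_0\cap K_1,K_2,\dots,K_m)$. ∎

We may therefore call such a list simply *good* or *bad*.

### 3.1. Cloning

Fix finite groups $K\le B$. A *marked group* is a finite group $D\ge K$ with a homomorphism $\pi:D\to B$ restricting to the inclusion on $K$. Morphisms are embeddings that fix $K$ pointwise and commute with $\pi$. For $V\le B$, write
$$D[V]=D\cap\pi^{-1}(V).$$

A *cloning functor* is a functor $\Delta$ from marked groups to marked groups, with $D$ a marked subgroup of $\Delta(D)$ and $\Delta(e)$ extending $e$, such that for $K\le E\le D$:

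- **(C1)** $D\cap\Delta(E)=E$;
- **(C2)** $\Sigma(D)$ and $\Sigma(\Delta(E))$ are conditionally independent over $\Sigma(E)$.

Its *tower* is defined by $\Lambda_\varnothing=K$ and
$$\Lambda_{I+k}=\Delta(\Lambda_I)\le\Delta(\Lambda_{[k-1]})=\Lambda_{[k]}\qquad(I\subseteq[k-1]).$$
If $I\subseteq J$, then $\Lambda_I\le\Lambda_J$.

**Lemma 5.** *Let $V_1,\dots,V_m\le B$ and $F=\bigcap_jV_j$. If the list $(\Lambda_{[m+1]-l}[F])_{l\in[m+1]}$ is good, then so is $(K,\Lambda_{\{1\}}[V_1],\dots,\Lambda_{\{1\}}[V_m])$.*

*Proof.* Put $F_0=B$ and $F_k=V_1\cap\dots\cap V_k$. For $1\le k\le m+1$, let $T_k$ be the list of the $m+1$ groups
$$\Lambda_{[k]-l}[F_{k-1}]\quad(l\le k),\qquad \Lambda_{[k]}[F_{k-1}\cap V_j]\quad(k\le j\le m).$$
The two lists in the statement are $T_{m+1}$ and $T_1$. We show that if $T_k$ is bad and $k\le m$, then $T_{k+1}$ is bad.

Consider the member $R=\Lambda_{[k]}[F_k]$ of $T_k$. Badness at $R$ gives bounded functions with $\mathbb E(fuv)\ne0$, where:

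- $f$ is $\Sigma(R)$-measurable and $f\perp\partial R$;
- $u$ is $\Sigma(\Lambda_{[k-1]}[F_{k-1}])$-measurable;
- $v$ is a product of functions belonging to the other $m-1$ groups.

In particular, $\mathbb E(fv\mid\Sigma(\Lambda_{[k-1]}))\ne0$.

Both $\Lambda_{[k]}$ and $\Lambda_{[k+1]-k}$ are copies of $\Delta(\Lambda_{[k-1]})$. The canonical isomorphism between them fixes $\Lambda_{[k-1]}$, commutes with $\pi$, and replaces the index $k$ by $k+1$. Denote transport along it by a prime. By (C2),
$$\mathbb E(ff'vv')=\big\|\mathbb E(fv\mid\Sigma(\Lambda_{[k-1]}))\big\|_2^2>0.$$

The function $vv'$ is measurable in the join of the algebras of the $m-1$ groups
$$\Lambda_{[k+1]-l}[F_{k-1}]\quad(l<k),\qquad\Lambda_{[k+1]}[F_{k-1}\cap V_j]\quad(j>k).$$
Apply the induction hypothesis at $\Lambda_{[k+1]}[F_k]$, which contains $R$ and $R'$. It shows that $ff'$ is not orthogonal to the join of the algebras of
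$$\Lambda_{[k+1]-l}[F_k]\quad(l<k),\qquad\Lambda_{[k+1]}[F_k\cap V_j]\quad(j>k).$$
These groups, together with $R$ and $R'$, form $T_{k+1}$. By (C1), the algebra $\partial R$ is the same in $T_{k+1}$ as in $T_k$. So $f$ witnesses that $T_{k+1}$ is bad. ∎

### 3.2. Split extensions and the case $m=1$

**Lemma 6.**

1. *For a finite group $N\rtimes B$ and $V_1,\dots,V_m\le B$, the list $(B,N\rtimes V_1,\dots,N\rtimes V_m)$ is good.*
2. *Let $K,K_1,\dots,K_m\le U$, and let $\rho:U\to B$ be a homomorphism of finite groups that is injective on $K$. Let $f\in L^2(\Sigma(K))$. If the transport of $f$ along $\rho|_K$ is orthogonal to $\bigvee_i\Sigma(\rho K_i)$, then $f\perp\bigvee_i\Sigma(K_i)$.*

*Proof.* (1) The map $n\mapsto(b^{-1}nb)_{b\in B}$ embeds $N$ equivariantly in $N^B$. So it suffices to treat $(B,N^B\rtimes V_1,\dots,N^B\rtimes V_m)$.

Use marked groups with $K=B$. Let $\Delta(D)=N^D\rtimes D$, with $\pi$ trivial on $N^D$. Condition (C1) is clear, and (C2) follows from Lemma 2.

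Put $F=\bigcap V_j$, $G=\Lambda_{[m]}[F]$ and $G_l=\Lambda_{[m]-l}[F]$. Choose representatives $T$ for the cosets $Ft$ in $B$. For every $I$, the group $\Lambda_I$ is the disjoint union of the cosets $\Lambda_I[F]t$, $t\in T$. Hence, compatibly for all $l\le m$,
$$\Lambda_{[m+1]-l}[F]=(N^T)^{G_l}\rtimes G_l\ \le\ (N^T)^G\rtimes G.$$
Lemma 2 for the functor $D\mapsto(N^T)^D\rtimes D$ shows that $(\Lambda_{[m+1]-l}[F])_{l\in[m+1]}$ is good at $G$. Apply Lemma 5.

(2) Identify $K$ with $\rho K$, and let $W=U\circ_KB$. Embed $U$ and $B$ in $W\times B$ by $u\mapsto(u,\rho u)$ and $b\mapsto(b,b)$. These embeddings agree on $K$. With $N=W\times1$, we have $W\times B=N\rtimes B$ and $K_i\le N\rtimes\rho K_i$. Apply (1). ∎

**The case $m=1$.** Let $K,L\le B$ and $C=K\cap L$. Take $f\in L^2(\Sigma(K))$ with $f\perp\Sigma(C)$. Let $B'$ be a copy of $B$ over $L$, with corresponding $K'$ and $f'$. In $B\circ_LB'$, Lemma 2 gives
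$$\mathbb E(ff')=\|\mathbb E(f\mid\Sigma(L))\|_2^2.$$
Lemma 3(3) gives a homomorphism $\langle K,K'\rangle\to K\circ_CK'$. In its target, $f\perp\Sigma(K')$ by Lemma 2. Lemma 6(2) now gives $\mathbb E(ff')=0$. Thus $f\perp\Sigma(L)$, as required.

**From now on $m\ge2$.** All pairs are good, so (C2) follows from (C1).

### 3.3. Two further lemmas

**Lemma 7.** *Let $K,K_1,\dots,K_m\le U$ and $\mathcal J=\bigvee_i\Sigma(K_i)$. If $g\in L^2(\mathcal J)$, then $f=\mathbb E(g\mid\Sigma(K))$ is $\mathcal J$-measurable.*

*Proof.* Let $N=\mathbb F_2[U/K]^n$, and let $v_j$ be the basis vector of the coset $K$ in the $j$th summand. In $N\rtimes U$, each $v_j$ centralizes $K$, and the groups $v_jUv_j^{-1}$ intersect pairwise in $K$.

Let $g_j$ be the transport of $g$ under conjugation by $v_j$. Since pairs are good, the functions $g_j-f$ are pairwise orthogonal. So the average of the $g_j$ is within $\|g\|_2/\sqrt n$ of $f$. This average is measurable in $\bigvee_i\Sigma(N\rtimes K_i)$. Lemma 6(1) therefore gives
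$$\|f-\mathbb E(f\mid\mathcal J)\|_2\le\|g\|_2/\sqrt n.$$
Let $n\to\infty$. ∎

**Lemma 8.** *Let $K,K_1,\dots,K_m\le B$ and $F=\bigcap_iK_i$. If $B=FK$, then $(K,K_1,\dots,K_m)$ is good.*

*Proof.* For a marked group $D$, let $\Delta(D)$ be the subgroup of $(D\circ_KB)\times B$ generated by the copy $\{(d,\pi d)\}$ of $D$ and the copy $\{(b,b)\}$ of $B$. Mark it by the second projection. By Lemma 3, this is a cloning functor with $\Delta(K)=B$.

Let $B'=\Lambda_{\{m+1\}}$ and $F'=B'[F]$. For $I\subseteq[m]$, the hypothesis gives $\Lambda_I=\Lambda_I[F]K$ and $B'=F'K$. Thus $K$ permutes with both $\Lambda_I[F]$ and $F'$, and hence with $J_I=\langle\Lambda_I[F],F'\rangle$. It follows that
$$\Lambda_{I+(m+1)}=J_IK,\qquad\Lambda_{I+(m+1)}[F]=J_I(K\cap F)=J_I.$$

Put $C=K\cap F$, $G=\Lambda_{[m]}[F]$ and $G_l=\Lambda_{[m]-l}[F]$. The first projection and Lemma 3(3) give a homomorphism $J_{[m]}\to G\circ_CF'$. It is the identity on $G$ and maps $J_{[m]-l}$ onto $G_l\circ_CF'$.

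Suppose $f\in L^2(\Sigma(G))$ is orthogonal to $\bigvee_l\Sigma(G_l)$. By Lemma 2 it is orthogonal to $\bigvee_l\Sigma(G_l\circ_CF')$. By Lemma 6(2) it is orthogonal to $\bigvee_l\Sigma(J_{[m]-l})$. Hence Lemma 5 applies, with $V_j=K_j$. ∎

### 3.4. Arbitrary lists

Let $K,K_1,\dots,K_m\le B$ be arbitrary, and put $F=\bigcap_iK_i$. For a marked group $D$, define
$$\Delta(D)=D^B\rtimes B,$$
marked by the projection to $B$. Embed $D$ by $d\mapsto\bar d\,\pi(d)$, where $\bar d$ is the constant function. This is a cloning functor, and $\Delta(E)\cap\Delta(E')=\Delta(E\cap E')$. Put $G_I=\Lambda_I[F]$. Induction on the largest index gives
$$G_I\cap G_J=G_{I\cap J}.\tag{1}$$

Choose $u:B\to K$ with $u(kb)=ku(b)$ for $k\in K$. In $K^B\rtimes B$ we have $uku^{-1}=\bar k\,k$. So $b\mapsto ubu^{-1}$ embeds $B$ in $\Delta(K)$ as a marked group. It maps $K_j$ into $\Delta(K)[K_j]$, and both groups meet $K$ in $K\cap K_j$.

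By Lemma 5, it therefore suffices to prove that $(G_{[m+1]-l})_{l\in[m+1]}$ is good. Suppose it is bad. We will construct arbitrarily many orthogonal functions of equal norm, all having the same nonzero inner product with one function of fixed norm.

**Step 1: moving a correlation.** For an $m$-element set $\tau$ of positive integers and $b>\max\tau$, put
$$\mathcal J(\tau,b)=\bigvee_{l\in\tau}\Sigma(G_{\tau+b-l}),\qquad\mathcal Z(\tau)=\Sigma(G_\tau)\cap\mathcal J(\tau,b).$$
The configurations for different $b$ are isomorphic over $\Lambda_\tau$, so $\mathcal Z(\tau)$ does not depend on $b$.

By badness, some bounded $\mathcal J([m],m+1)$-measurable function has a conditional expectation on $\Sigma(G_{[m]})$ that is not measurable in $\bigvee_l\Sigma(G_{[m]-l})$. Subtract its conditional expectation on the latter algebra. By Lemma 7, we obtain
$$0\ne\varphi\in L^\infty(\mathcal Z([m])),\qquad\varphi\perp\bigvee_{l\in[m]}\Sigma(G_{[m]-l}).\tag{2}$$

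For $0\le j<m$, let $\tau=\{j+1,\dots,j+m\}$, $a=j+m+1$ and $\tau'=\{j+2,\dots,a\}$. We claim that
$$\mathcal Z(\tau)\subseteq\mathcal Z(\tau')\vee\mathcal W_j,\qquad\text{where }\ \mathcal W_j=\bigvee_{l\in\tau\cap\tau'}\Sigma(G_{\tau+a-l}).\tag{3}$$

Take $b>a$. Since $\mathcal Z(\tau)\subseteq\mathcal J(\tau,b)$, every $g\in L^2(\mathcal Z(\tau)\vee\mathcal W_j)$ is measurable in
$$\Sigma(G_{\tau'+b-a})\vee\bigvee_{l\in\tau\cap\tau'}\Sigma(G_{\tau+a+b-l}).$$
The first of these $m$ groups lies in $G_{\tau'+b}$. By Lemma 4(1) and equation (1), $\mathbb E(g\mid\Sigma(G_{\tau'+b}))$ is $\mathcal J(\tau',b)$-measurable. By Lemma 7, $\mathbb E(g\mid\Sigma(G_{\tau'}))$ is then $\mathcal Z(\tau')$-measurable.

Thus $\Sigma(G_{\tau'})$ and $\mathcal Z(\tau)\vee\mathcal W_j$ are conditionally independent over $\mathcal Z(\tau')$. Consequently, for $z\in L^2(\mathcal Z(\tau))$,
$$\mathbb E(z\mid\Sigma(G_{\tau'})\vee\mathcal W_j)=\mathbb E(z\mid\mathcal Z(\tau')\vee\mathcal W_j).$$
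The left side equals $z$, because $\Sigma(G_{\tau'})\vee\mathcal W_j=\mathcal J(\tau,a)$. This proves (3).

For $l\in\tau\cap\tau'$, the set $\tau+a-l$ contains no integer congruent to $l$ modulo $m$. So every $\mathcal W_j$ lies in
$$\mathcal S=\bigvee_{l\in[m]}\Sigma(G_{[2m]\setminus\{l,l+m\}}).$$
Let $w=\{m+1,\dots,2m\}$. Iterating (3) shows that $\varphi$ is measurable in $\Sigma(G_w)\vee\mathcal S$. Since $\varphi\neq0$, we can fix
$$\xi\in L^\infty(\mathcal S),\qquad\chi\in L^\infty(\Sigma(G_w)),\qquad\delta=\mathbb E(\varphi\xi\chi)\ne0.\tag{4}$$

**Step 2: constructing many copies.** Fix $n$, and abbreviate
$$D=\Lambda_{[m]},\quad D_l=\Lambda_{[m]-l},\quad G=D[F],\quad E_l=D_l[F],\quad C=K\cap F.$$
Let $G'$ be a copy of $G$ over $C$, via $g\mapsto g'$, and let $\Gamma(E)=E\circ_CG'$. Define
$$M=\Gamma(G)^n\rtimes S_n,\qquad M_l=\Gamma(E_l)^n\rtimes S_n.$$
Let $\iota_i:G\to M$ send $g$ to the tuple with $g$ in position $i$ and $g'$ elsewhere. Choose $s_i\in S_n$ with $\iota_i(g)=s_i\iota_1(g)s_i^{-1}$. Each $s_i$ centralizes $\iota_1(C)$, and $\iota_1(E_l)\le M_l$.

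*Claim.* There are a marked group $D^*$, morphisms $e_1,\dots,e_n:D\to D^*$, subgroups $D_l^*\le D^*$, and a surjective homomorphism $\rho:D^*[F]\to M$ such that
$$e_i(D_l)\le D_l^*,\qquad\rho\circ e_i|_G=\iota_i,\qquad\rho(D_l^*[F])\le M_l.\tag{5}$$

To prove this, let $Y$ be the quotient of $D\times M$ by the identifications $[dg,y]=[d,\iota_1(g)y]$ for $g\in G$. It has a free left $D$-action and a commuting right $M$-action. It maps to $B/F$ by $[d,y]\mapsto\pi(d)F$. The fibre over $F$ is $Y_0=\{[1,y]:y\in M\}$, a copy of $M$.

Let $D^*$ consist of the pairs $(\gamma,b)$, where $b\in B$ and $\gamma$ is a permutation of $Y$ that commutes with $M$ and covers left multiplication by $b$ on $B/F$. Put $\pi(\gamma,b)=b$. The left action, together with $\pi$, embeds $D$ in $D^*$.

The group $D^*[F]$ acts on $Y_0$ by left multiplications, which defines $\rho:D^*[F]\to M$. This map is onto, because any left multiplication on $Y_0$ extends by the identity elsewhere. Also $\rho|_G=\iota_1$.

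Define $t_i\in\ker\pi$ by $t_i[k,y]=[k,s_iy]$ for $k\in K$, fixing all other points. This is well defined because $K\cap G=C$ and $s_i$ centralizes $\iota_1(C)$. The element $t_i$ centralizes $K$, and $\rho(t_i)=s_i$. Thus $e_i(d)=t_idt_i^{-1}$ is a morphism with $\rho e_i|_G=\iota_i$.

Finally, let $D_l^*$ be the stabilizer of
$$Y_l=\{[d,y]:d\in D_l,\ y\in M_l\}.$$
It contains $D_l$. It also contains $t_i$. Indeed, if $d\in D_l$ has the form $kg$ with $k\in K$ and $g\in G$, then $g\in E_l$, so for $y\in M_l$ we have $t_i[d,y]=[k,s_i\iota_1(g)y]\in Y_l$. The other points of $Y_l$ are fixed. Since $Y_l\cap Y_0=\{[1,y]:y\in M_l\}$, we get $\rho(D_l^*[F])\le M_l$. This proves the claim.

**Step 3: orthogonality.** For $0\le k\le m$, put $P_k=\Delta^k(D^*)$. Define subgroups $P_{k,l}\le P_k$ by $P_{0,l}=D_l^*$ and
$$P_{k,l}=\begin{cases}\Delta(P_{k-1,l})&k\ne l,\\ P_{k-1,l}&k=l.\end{cases}$$
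The embeddings $\Delta^m(e_i):\Lambda_{[2m]}\to P_m$ map $\Lambda_{[2m]\setminus\{l,l+m\}}$ into $P_{m,l}$. They all agree on $\Lambda_w=\Delta^m(K)$. Transport the functions in (4) along them, obtaining $\varphi_i$, $\xi_i$ and a single function $\chi^*$.

We claim that for $i\ne j$,
$$\varphi_i\varphi_j\perp\bigvee_l\Sigma(P_{m,l}[F]).\tag{6}$$
Suppose not. The function $\varphi_i\varphi_j$ is $\Sigma(P_0[F])$-measurable. We have $P_{k,k}\le P_{k-1}$ and $P_{k-1}\cap P_{k,l}=P_{k-1,l}$. Apply Lemma 4(1) at $P_{k-1}[F]$, successively for $k=m,\dots,1$. It follows that $\varphi_i\varphi_j$ is not orthogonal to $\bigvee_l\Sigma(D_l^*[F])$. By (5), it is not orthogonal to $\bigvee_l\Sigma(\rho^{-1}M_l)$.

Let $Q=\rho^{-1}(\Gamma(G)^n)$, which contains $e_i(G)$ and $e_j(G)$. Every $\rho^{-1}M_l$ contains $\rho^{-1}S_n$, and $D^*[F]=(\rho^{-1}S_n)Q$. Lemma 8 applies at $Q$ and gives
$$\varphi_i\varphi_j\not\perp\bigvee_l\Sigma\big(\rho^{-1}(\Gamma(E_l)^n)\big).$$

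Let $\rho_i:Q\to\Gamma(G)$ be the $i$th coordinate of $\rho$, and put $Q_l=\rho_i^{-1}\Gamma(E_l)$. Each $Q_l$ contains $\rho^{-1}(\Gamma(E_l)^n)$. It also contains $e_j(G)$, since $\rho_ie_j(G)=G'$. Therefore $\varphi_i\not\perp\bigvee_l\Sigma(Q_l)$.

Since $\rho_ie_i$ is the identity on $G$, Lemma 6(2) gives $\varphi\not\perp\bigvee_l\Sigma(\Gamma(E_l))$. By Lemma 2, $\varphi\not\perp\bigvee_l\Sigma(E_l)$. This contradicts (2), and proves (6).

By (6), the functions $\varphi_i\xi_i$ are pairwise orthogonal. Each has norm $\|\varphi\xi\|_2$ and inner product $\delta$ with $\chi^*$. Bessel's inequality gives
$$n\delta^2\le\|\varphi\xi\|_2^2\,\|\chi\|_2^2.$$
The functions in (4) were fixed before $n$ was chosen, so this fails for large $n$. The induction is complete, and Theorem C is proved. ∎

## 4. Proof of Theorem A

Suppose that $A,B$ are ordered finite groups and that no ordered finite group $C$ satisfies $C\to(B)^A_{k,1}$.

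**An invariant random counterexample.** Write $H$ as an increasing union of finite groups $H_n$. For each order on $H_n$, fix a colouring witnessing the failure, and extend it arbitrarily to the set $\operatorname{Emb}(A,H)$ of all group embeddings.

Take independent uniform *labels* $U_h\in[0,1]$ for $h\in H$. Order $H_n\setminus\{1\}$ by the labels and take the corresponding colouring $c$. This gives a probability measure on the compact space
$$[0,1]^H\times[k]^{\operatorname{Emb}(A,H)},$$
on which $H$ acts through conjugation. Average this measure over $H_n$, and let $\mu$ be a weak limit point as $n\to\infty$. Then $\mu$ is invariant, and the labels are still independent and uniform.

For a group embedding $w:B\to H$, let $O_w$ be the event that:

- $U_{w(b)}$ is strictly increasing in $b\in B\setminus\{1\}$; and
- $c(w\circ e)$ is the same for all ordered embeddings $e:A\to B$.

This event is open, and it is null for the $n$th averaged measure whenever $w(B)\le H_n$. Hence
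$$\mu(O_w)=0.\tag{7}$$
The label $U_h$ is $\Sigma(\langle h\rangle)$-measurable, and $c(e)$ is $\Sigma(eA)$-measurable. So we have a system. Pass to the extension given by Theorem C.

**The labels are independent of proper subgroups.** We show that for a nontrivial cyclic group $E$, the labels of its generators are independent of $\bigvee_{D<E}\Sigma(D)$.

Let $D_1,\dots,D_r$ be the proper subgroups of $E$. Let $u$ be a bounded function of those labels with mean zero, and let $\psi_i$ be $\Sigma(D_i)$-measurable with $|\psi_i|\le1$.

Put $V=\bigoplus_i\mathbb F_2[E/D_i]^n$. Let $v_{i,j}$ be the basis vector of $D_i$ in the $j$th copy of $\mathbb F_2[E/D_i]$. For $\omega\in[n]^r$, conjugate $E$ in $V\rtimes E$ by $\sum_iv_{i,\omega_i}$, and denote the transported functions by $u_\omega$ and $\psi_{i,\omega}$.

These conjugates of $E$ are distinct, so their sets of generators are disjoint and the $u_\omega$ are independent. Also $\psi_{i,\omega}$ does not depend on $\omega_i$. Averaging over $\omega$ and applying Cauchy–Schwarz once in each coordinate gives
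$$\Big|\mathbb E\,u\prod_i\psi_i\Big|^{2^r}\le\frac1{n^{2r}}\sum_{\omega^0,\omega^1}\mathbb E\prod_{\epsilon\in\{0,1\}^r}u_{(\omega_1^{\epsilon_1},\dots,\omega_r^{\epsilon_r})}.$$
A term vanishes unless $\omega_i^0=\omega_i^1$ for some $i$. The right side is therefore $O(1/n)$, which proves the assertion.

**Sampling one subgroup at a time.** For each isomorphism type of ordered finite group $D$, choose a $[0,1]$-valued random variable $\eta_D$ generating $\Sigma(D)$. Transport it to all ordered groups of that type. This is unambiguous because ordered finite groups are rigid. Let $\kappa_D$ be a regular conditional distribution of $\eta_D$ given $(\eta_E)_{E<D}$, with subgroups carrying the induced order.

List the subgroups of an ordered finite group in nondecreasing order of size. Every subgroup preceding $D$ meets $D$ in a proper subgroup of $D$. By Theorem C, the conditional distribution of $\eta_D$ given all earlier variables is therefore $\kappa_D$. So successive sampling from these kernels produces the true joint distribution.

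By Ramsey's theorem, choose $N$ such that every $k$-colouring of the $(|A|-1)$-subsets of $[N]$ has a homogeneous set of size $|B|-1$. A *cell* is a group of size at most $|B|$ whose underlying set is contained in $\{0,\dots,N\}$, with identity $0$ and the natural order. Subgroups of cells are cells. Different cells need not have compatible multiplications.

Sample a variable $\eta_D$ for every cell, in nondecreasing order of size, using $\kappa_D$ and the values already assigned to its proper subgroups. On the subgroups of any one cell, this produces the true joint distribution.

The variable of a cell isomorphic to $A$ determines a colour. The variable of a nontrivial cyclic cell determines labels for its generators. As shown above, these labels are independent and uniform, conditionally on everything sampled earlier. Hence, with positive probability, every generator $g\in[N]$ of every nontrivial cyclic cell receives a label in $((g-1)/N,g/N)$. On this event, the labels in every cell increase with its order.

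For each $(|A|-1)$-subset $S\subseteq[N]$, exactly one cell on $S\cup\{0\}$ is isomorphic to the ordered group $A$. Colour $S$ by the colour of that cell. A homogeneous set gives a cell isomorphic to $B$ in which all ordered copies of $A$ have the same colour.

There are only finitely many cells. So some fixed cell isomorphic to $B$ has, with positive probability, both increasing labels and monochromatic ordered copies of $A$. Its variables have the true joint distribution, contradicting (7). ∎

## 5. Proof of Theorem B

Root orders restrict to subgroups and extend to overgroups. Choosing generators in order of increasing size shows that the product in Theorem B is the number of root orders on $A$.

**The Ramsey property.** A root order determines a linear order as follows. Compare nontrivial $p$-elements $g$:

1. first by their orders;
2. then by the chains of subgroups of $\langle g\rangle$, lexicographically from the bottom using $\prec$;
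3. finally by the least positive $a$ with $g=x_{\langle g\rangle}^a$.

Put the identity first. Compare arbitrary elements by their $p$-parts at the least prime where these differ.

Conversely, a linear order determines a root order. Recursively, let $x_Y$ be the least generator of a $p$-child $Y$ of $Z$ satisfying $x_Y^p=x_Z$, and order the $p$-children by these generators.

Both constructions commute with restriction to subgroups, and the second undoes the first. Given root-ordered $A,B$, apply Theorem A to their associated linear orders, and give the resulting group $C$ its associated root order. Ordered embeddings into $C$ preserve root orders, and root-ordered embeddings $A\to B$ preserve the linear orders. Thus $C$ is the required Ramsey witness.

**Uniqueness of the invariant measure.** Let $\mathcal R$ be the compact space of root orders on $H$. Take a probability measure on $\mathcal R$ invariant under conjugation, and pass to the extension given by Theorem C. We recover the orders from limiting ranks, in the spirit of [10].

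Let $Y$ be a $p$-child of $Z$. Form the central product over $Z$ of $Y$ and copies $Q_1,\dots,Q_n$ of $Y$. Define
$$R_Y=\mathbb E(1_{Q_1\prec Y}\mid\Sigma(Y)).$$
This does not depend on $n$. The groups $\langle Y,Q_i\rangle$ intersect pairwise in $Y$, so the functions $1_{Q_i\prec Y}-R_Y$ are orthogonal. Hence
$$\Big\|\frac1n\sum_i1_{Q_i\prec Y}-R_Y\Big\|_2\le n^{-1/2}.\tag{8}$$

Automorphisms fixing $Z$ permute $Y,Q_1,\dots,Q_n$ arbitrarily. So the rank of $Y$ among them is uniform and independent of $\Sigma(Z)$. By (8), $R_Y$ is uniform on $[0,1]$ and independent of $\Sigma(Z)$.

The automorphisms of $Y$ fixing $Z$ pointwise preserve $R_Y$, and they act transitively on the generators $x$ with $x^p=x_Z$. Thus, given $\Sigma(Z)$, the pair $(R_Y,x_Y)$ is uniform on the product of $[0,1]$ and this set of generators.

Now list the cyclic subgroups of prime-power order of a finite group by nondecreasing size. Every earlier subgroup meets $Y$ inside $Z$. By Theorem C, $(R_Y,x_Y)$ remains uniform given all earlier pairs.

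If $Y,Y'$ are $p$-children of $Z$, then $Z$ is central in $\langle Y,Y'\rangle$. We can therefore use the same $Q_i$ for both, in a central product with $\langle Y,Y'\rangle$. By (8), $Y\prec Y'$ implies $R_Y\le R_{Y'}$ almost surely. Ties have probability zero, so the variables $R_Y$ determine $\prec$. It follows that the root order on each finite subgroup is uniformly distributed.

Since $H$ is locally finite, every nonempty closed $H$-invariant subset of $\mathcal R$ carries an invariant probability measure. We have shown that there is only one such measure. It has full support and is $\operatorname{Aut}(H)$-invariant. Thus $\mathcal R$ is minimal and uniquely ergodic.

**The degrees.** Fix a finite group $A$. Give a target group $B$ any root order, and apply the Ramsey property successively for each root order on $A$. This bounds $t(A)$ above by the number of root orders on $A$.

By minimality and compactness, there is a finite group $B$ such that every root order on $B$ contains a copy of every root order on $A$. This is the *expansion property*. Given any finite $C$, fix a root order on it, and colour each embedding $A\to C$ by the root order it induces on $A$. Every copy of $B$ receives all these colours. This proves the formula for $t(A)$.

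**The universal minimal flow.** By Lemma 3(2), finite groups can be amalgamated without additional intersections. Root orders on two subgroups that agree on their intersection extend to a common root order. Hence root-ordered finite groups form a Fraïssé class of rigid structures, whose limit is a precompact relational expansion of $H$.

By the Kechris–Pestov–Todorčević correspondence [11], in the form proved by Nguyen Van Thé [15], the orbit closure of such an expansion is the universal minimal flow if its age has the Ramsey and expansion properties. We have proved both properties, and the orbit closure is $\mathcal R$. ∎
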